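\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathbb A}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\<{\langle}
\def\>{\rangle}
\def\GL{{\rm GL}}
\def\Ind{{\rm Ind}}
\def\Hom{{\rm Hom}}
\def\Coh{{\rm Coh}}
\def\sg{{\rm sg}}
\def\autc{{\rm Aut}(\C)}
\def\G{\mathcal G}
\def\T{\mathcal T}
\def\F{\mathcal F}
\def\M{\mathcal M}
\def\cE{\mathcal E}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\cY{\mathcal Y}
\def\Whit{\mathcal W}
\def\ba{\mathbf a}
\def\bb{\mathbf b}
\def\bs{\mathbf s}
\def\bG{\mathbf G}
\def\bH{\mathbf H}
\def\bP{\mathbf P}
\def\bR{\mathbf R}
\def\m{\mathfrak m}
\def\tF{\widetilde F}
\def\du{^{\sf v}}

\title[Critical values of $L$-functions]{Critical values of Rankin--Selberg $L$-functions for $\GL_n\times\GL_m$ over an arbitrary number field}
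\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{\bf Introduction and statements of results}

Raghuram \cite[Thm.\,1.1]{R} expressed the critical values of $L$-functions for $\GL_n\times\GL_{n-1}$ over a number field $F$ in terms of Betti--Whittaker periods and an archimedean constant, assuming that the two highest weights interlace. In this article we remove the interlacing hypothesis for regular weights, we allow ranks $(n,m)$ other than $(n,n-1)$, and we replace the archimedean constant by a power of $2\pi i$ times an algebraic number. The field $F$ remains arbitrary, no self-duality is assumed, and central values are included. The formula obtained has the shape that Deligne's conjecture predicts for a tensor product of motives.

\subsection{\bf $L$-functions for $\GL_n\times\GL_m$}
We use the notation of \cite{R}. Thus $d=[F:\Q]$, $S_r$ is the set of real places, $\iota$ runs over $\Hom(F,\C)$, and $G_n={\rm Res}_{F/\Q}\GL_n$. Let $\Pi\in\Coh(G_n,\mu\du)$ and $\Sigma\in\Coh(G_m,\lambda\du)$ be cohomological cuspidal representations. The weight $\mu$ is \emph{regular} if $\mu^\iota_1>\dots>\mu^\iota_n$ for all $\iota$. Put
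$$
\pi=\Pi\otimes|\ |^{(1-n)/2},\quad \rho=\Sigma\otimes|\ |^{(1-m)/2},\quad
x_i^\iota=\mu_i^\iota+1-i,\quad y_k^\iota=\lambda_k^\iota+1-k .
$$
The critical points of $L(s,\pi\times\rho)$ are integers. We let $\autc$ act on $\pi$ through its action on $\Pi$. If $n$ is odd and $v\in S_r$, the Langlands parameter of $\pi_v$ has a single one-dimensional summand ${\rm sgn}^e|\ |^c$, and we set $\sg_v(\pi)=(-1)^{e+c}$. If $n$ is even we set $\sg_v(\pi)=0$. Throughout, \emph{$nm$ is assumed to be even if $F$ has no CM subfield}. This excludes critical points only when $F$ is totally real.

Let $\T_n$ be the group of pairs $\ba=(a,t)$, where $a$ is an integral strongly pure weight for $G_n$, not necessarily dominant, and $t\in\Z^{S_r}$. We require $t=0$ if $n$ is odd, and that each $t_v$ have the parity of the purity weight of $a$ if $n$ is even. This group is free of finite rank. The group $\autc$ acts on $a$ as on any weight, and fixes $t$. A critical point $j$ determines two \emph{types} $\ba=(a,t)\in\T_n$ and $\bb=(b,t')\in\T_m$:
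\begin{equation}\label{eq:type}
\begin{aligned}
a_i^\iota&=\#\{k: x_i^\iota+y_k^\iota+j\geq1\},&\qquad t&=(-1)^{j-1}\sg(\rho),\\
b_k^\iota&=\#\{i: x_i^\iota+y_k^\iota+j\geq1\},& t'&=(-1)^{j-1}\sg(\pi).
\end{aligned}
\end{equation}
We write $u\sim u'$ if, for every $\sigma\in\autc$, applying $\sigma$ to $u/u'$ gives the same quotient formed with the $\sigma$-conjugate data.

\begin{thm}\label{thm:main}
Let $F$ be any number field. To every $\Pi\in\Coh(G_n,\mu\du)$ with $\mu$ regular, and every $\ba\in\T_n$, one can attach $P(\pi,\ba)\in\C^\times$ with the following properties.
\begin{enumerate}
\item $P(\pi,\ba+\ba')\sim P(\pi,\ba)P(\pi,\ba')$.
\item Let $\mu$ and $\lambda$ be regular. If $F$ has no CM subfield and both $n$ and $m$ are even, assume also that $\mu^\iota_{n/2}-\mu^\iota_{n/2+1}\geq2$ for all $\iota$. Then for every critical point $j$,
$$
L_f(j,\pi\times\rho)\ \sim\ \kappa(\ba,\bb,(-1)^j)\,(2\pi i)^{jdnm/2}\,P(\pi,\ba)\,P(\rho,\bb),
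$$
where $\ba,\bb$ are given by \eqref{eq:type} and $\kappa$ is a nonzero algebraic number depending only on $F$ and the arguments shown. In particular, the quotient of the two sides lies in $\Q(\Pi,\Sigma)$.
\item For each permissible signature $\epsilon$, the Betti--Whittaker period satisfies
$$
p^\epsilon(\Pi)\ \sim\ p_\infty(\Pi_\infty,\epsilon)\,P(\pi,\bs_n^\epsilon),\qquad \bs^\epsilon_n=\big((n-1,\dots,1,0),t\big),
$$
where $t=\epsilon$ for even $n$, $t=0$ for odd $n$, and $p_\infty(\Pi_\infty,\epsilon)\in\C^\times$.
\end{enumerate}
\end{thm}

So finitely many periods of $\Pi$ account for its contribution to all these critical values, whatever the rank and the weight of $\Sigma$. For $m=n-1$ the only hypothesis is that $\mu$ and $\lambda$ are regular.

For weights that need not be regular, we weaken interlacing to the condition
\begin{equation}\label{eq:weak}
\mu_i^\iota=\mu^\iota_{i+1}\ \Longrightarrow\ a_i^\iota>a^\iota_{i+1},\qquad
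\lambda_k^\iota=\lambda^\iota_{k+1}\ \Longrightarrow\ b_k^\iota>b^\iota_{k+1}.
\end{equation}
It holds for all interlacing weights and for all regular weights. In the situation of the next theorem, Prop.\,\ref{prop:compare} gives a period formula, which reduces to that of \cite{R} in the interlacing case.

\begin{thm}\label{thm:weak}
Suppose that $n+m$ is odd or that $F$ has a CM subfield. Let $j$ be a critical point satisfying \eqref{eq:weak}. Then the vanishing of $L_f(j,{}^\sigma\pi\times{}^\sigma\!\rho)$ is independent of $\sigma$. If $\pi',\rho'$ have the same archimedean components as $\pi,\rho$, then
$$
L_f(j,\pi\times\rho)\,L_f(j,\pi'\times\rho')\ \sim\ L_f(j,\pi\times\rho')\,L_f(j,\pi'\times\rho),
$$
provided the right hand side is nonzero.
\end{thm}

The closest earlier results are the following. For interlacing weights, Li--Liu--Sun \cite{LLS} determined how the archimedean constant of \cite{R} varies with the critical point. Jin--Li--Liu--Sun \cite{JLLS} treated balanced weights for $\GL_n\times\GL_n$ over fields with a CM subfield, and Hida \cite{Hi} treated ranks at most two. Ratios of successive critical values are known over totally real and totally imaginary fields \cite{HR,R2}. For conjugate self-dual representations over CM fields, unitary Shimura varieties lead to formulas of the shape (2); see \cite{HL,GHL}. For Hilbert modular forms, (1) and (3) are a form of Shimura's period factorization, for which see Yoshida \cite{Yo1}. Chen \cite{Ch} proved the cross-ratio formula of Thm.\,\ref{thm:weak} for $F=\Q$ and $nm$ even, when the entries of the minimal $K$-types of $\Pi_\infty$ and $\Sigma_\infty$, taken together, are at least $5$ and at mutual distance at least $6$. In Thm.\,\ref{thm:main} there is no condition on the distance between the two weights, so it applies when the centre is the only critical point.

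\smallskip

The idea of the proof is to add Hecke characters and dihedral representations to both $\pi$ and $\rho$ until they become an interlacing pair on some $\GL_N\times\GL_{N-1}$. Enlarging one factor in this way goes back to Mahnkopf \cite{Ma} and Grobner--Harris \cite{GH}. The comparison of representations with equal archimedean components is taken from Chen \cite{Ch}. The evaluation of archimedean constants on representations made from Hecke characters follows Grobner--Lin \cite{GL}; over a general field it rests on the theorems of Kings--Sprang \cite{KS} and Kufner \cite{Ku}.

The additional ingredient is that both factors are now Eisenstein. This frees us from finding auxiliary cusp forms of high rank, which are scarce over a general field. The period integral then diverges. It was regularized analytically by Ichino--Yamana \cite{IY} and Zydor \cite{Zy}, but we need a regularization that commutes with $\autc$. We construct one in \ref{sec:identity} by showing that the relevant part of the boundary has no derived coinvariants.

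\subsection{\bf Relation with Deligne's conjecture}
Yoshida \cite{Yo2} showed that Deligne's period \cite{De} of a tensor product of motives is a monomial in invariants of the two factors. The $P(\pi,\ba)$ are automorphic substitutes for these monomials, and agree with them when $\pi$ is made from Hecke characters. For general $\pi$ no motive is known, and we claim no comparison. Two predictions that can be stated without motives do follow. They extend the corollaries of \cite{R} on vanishing and on twisting.

\begin{cor}\label{cor:gross}
Let $\mu$ and $\lambda$ be regular, and suppose that the centre $j$ of $L(s,\pi\times\rho)$ is critical. Then $L_f(j,\pi\times\rho)=0$ if and only if $L_f(j,{}^\sigma\pi\times{}^\sigma\!\rho)=0$, for every $\sigma\in\autc$.
\end{cor}

\begin{cor}\label{cor:twist}
In the situation of Thm.\,\ref{thm:main}(2), let $\chi$ be a Hecke character with $\chi_\infty=1$, and put $|\bb|=((\sum_kb_k^\iota)_\iota,0)\in\T_1$. Then
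$$
L_f(j,\pi\times\rho\otimes\chi)\ \sim\ \kappa(\ba,\bb,(-1)^j)\,(2\pi i)^{jdnm/2}P(\pi,\ba)P(\rho,\bb)P(\chi,|\bb|).
$$
If $\sum_kb_k^\iota$ is independent of $\iota$, which is automatic when $F$ has no CM subfield, then $P(\chi,|\bb|)\sim\G(\chi)^{nm/2}$, where $\G(\chi)$ is the Gauss sum.
\end{cor}

One expects Thm.\,\ref{thm:main} for all weights, and we do not prove this. Our hypotheses on the weights keep certain auxiliary $L$-values away from the centre. Without them the method needs nonvanishing of central twisted values for $\GL_n$, which is not known. We also do not treat two odd ranks over a totally real field.

\section{\bf Rankin--Selberg $L$-functions and Eisenstein cohomology}

\subsection{\bf Notation and preliminaries}

\subsubsection{\bf The base field}
Let $F_1$ be the largest subfield of $F$ that is totally real or CM. A strongly pure weight is fixed by the product of any two conjugates of complex conjugation, so its $\iota$-component depends only on $\iota|_{F_1}$. We therefore often read $\iota$ as an embedding of $F_1$. There are two cases.
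\begin{itemize}
\item \emph{Case I:} $F_1$ is CM. Put $\tF=F$.
\item \emph{Case II:} $F_1$ is totally real. Put $\tF=F(\sqrt{-1})$; its largest CM subfield is $F_1(\sqrt{-1})$.
\end{itemize}
Fix a CM type $\Phi$ of the largest CM subfield of $\tF$. In Case II we identify $\Phi$ with $\Hom(F_1,\C)$.

\subsubsection{\bf Pure representations}
For $\pi$ of rank $n$ write $\pi(k)=\pi\otimes|\ |^k$ and $\pi^\natural=\pi(\frac{n-1}2)$. If $\pi^\natural$ is cuspidal and cohomological, we call the $x_i^\iota$ the \emph{exponents} of $\pi$. The \emph{mirror} of $x=x_i^\iota$ is $x^*=x^{\bar\iota}_{n+1-i}$. On $\C^\times$ the archimedean parameter of $\pi$ is the sum of the characters $z^x\bar z^{x^*}$, and $x+x^*=w(\pi)$ is constant.

A \emph{pure} representation is an isobaric sum of such cuspidal representations, all with the same $w$, whose exponents at each $\iota$ are distinct. It has \emph{regular weight} if these exponents differ by at least $2$. Both notions are stable under $\autc$, duality, integral twists and quadratic base change \cite{Cl,AC}. We will prove our results for pure representations.

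An \emph{elementary} representation is an algebraic Hecke character of $F$ or, in Case II, the automorphic induction of an algebraic Hecke character of $\tF$. By Weil's theorem, the exponents of a character of $\tF$ can be prescribed on its largest CM subfield subject only to $x+x^*$ being constant. The signs of a character of $F$ are arbitrary. Hence every pure $\pi$ has a \emph{model}: a pure sum $\pi^0$ of elementary representations with $\pi^0_\infty\cong\pi_\infty$. To \emph{twist} an elementary representation is to multiply the underlying character by one that is trivial at infinity.

\subsubsection{\bf Critical pairs}\label{sec:critical}
Put $\<\pi,\rho\>=L_f(1,\pi\times\rho)$. For each $\iota$, mark on the real line a \emph{black} point at each exponent $x$ of $\pi$, and a \emph{white} point at $-y-\frac12$ for each exponent $y$ of $\rho$. The archimedean factors on the two sides of the functional equation are products of terms
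$$
\Gamma_\C(s+\max(x+y,x^*+y^*)),\qquad \Gamma_\C(1-s-\min(x+y,x^*+y^*)).
$$
So $s=1$ is critical if and only if the mirror reverses the order of every pair consisting of a black and a white point. We then call $(\pi,\rho)$ \emph{critical}, and write $\ba_\pi(\rho)$ and $\ba_\rho(\pi)$ for the types \eqref{eq:type} with $j=1$. The number $a_i^\iota$ counts the white points below $x_i^\iota$.

The \emph{centres} of $\pi$ and $\rho$ on the line are $w(\pi)/2$ and $-(w(\rho)+1)/2$. The pair is \emph{central} if they coincide. If a critical pair is not central, then $\<\pi,\rho\>\neq0$, by \cite{JS1,Sh} and the functional equation.

\subsubsection{\bf Families}
A \emph{family} is a function $\sigma\mapsto u(\sigma)$ on $\autc$. An expression in automorphic data defines a family by conjugating all the data. We write $u\sim u'$ if $u(\sigma)=\sigma(e)u'(\sigma)$ for some $e\in\C$ and all $\sigma$; this agrees with the earlier usage. Nowhere vanishing families modulo $\sim$ form a group $\cP$. We write $u\approx u'$ if $u\sim cu'$ for a nowhere vanishing family $c$ that depends only on the archimedean components of the representations named in the statement. In particular, $c$ does not depend on how these split into cuspidal summands. Haar measures at finite places are taken to be rational.

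Let $t_\sigma\in\widehat\Z^\times$ satisfy $\sigma(\psi(z))=\psi(t_\sigma z)$ for the standard additive character $\psi$ on the finite ad\`eles. Write $\G(\pi)$ for the Gauss sum of $\omega_\pi$, so that $\sigma(\G(\pi))=\sigma(\omega_\pi(t_\sigma))\G({}^\sigma\pi)$. Local $L$-factors at finite places commute with $\autc$. The product of the finite $\varepsilon$-factors transforms like the Gauss sum of the determinant, up to a factor depending only on $F$ and the rank \cite[\S5]{De}, \cite[\S7]{He}. For a critical pair the functional equation therefore gives
\begin{equation}\label{eq:fe}
\<\pi,\rho\>\ \approx\ \G(\pi)^m\,\G(\rho)^n\,\<\pi\du,\rho\du(-1)\>.
\end{equation}

\subsubsection{\bf Hecke $L$-values}\label{sec:hecke}
We use Deligne's conjecture for Hecke characters, due to Blasius \cite{Bl} for CM fields and to Kufner \cite{Ku} in general: if $j$ is critical for an algebraic Hecke character $\theta$ of $\tF$, with motive $M(\theta)$, then
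\begin{equation}\label{eq:kufner}
L_f(j,\theta)\ \sim\ c^+\big({\rm Res}_{\tF/\Q}M(\theta)(j)\big).
\end{equation}

\begin{lem}\label{lem:nonvan}
Let $s=1$ be critical for algebraic Hecke characters $\theta_1,\dots,\theta_r$ of $\tF$, and let $T$ be a finite set of finite places. There is a character $\nu$ of finite order, unramified at $T$, with $L_f(1,\theta_i\nu)\neq0$ for all $i$.
\end{lem}

\begin{proof}
Choose an odd prime $\ell$ that splits completely in $\tF$ and is prime to $T$ and to the conductors. Every CM type is ordinary at $\ell$. Let $\Gamma\cong\Z_\ell^k$ be the Galois group of the compositum of the $\Z_\ell$-extensions of $\tF$. The interpolation theorem of Kings--Sprang \cite[\S5]{KS} gives a bounded measure $m_i$ on $\Gamma$ with the following property. Suppose that the $\ell$-adic avatar of $\nu$ factors through $\Gamma$, and that $\theta_i\nu$ is critical with the same CM type $\{\iota:x^\iota\geq0\}$ as $\theta_i$. Then $\int\nu\,dm_i$ is $L_f(1,\theta_i\nu)$ times a nonzero constant and finitely many factors of Euler type.

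Take for $\nu$ a large and sufficiently divisible power of a character with exponent $1$ on that CM type and $0$ elsewhere. The Euler product then converges absolutely, and the Euler type factors are nonzero for reasons of absolute value. So $m_i\neq0$. The algebra of bounded measures on $\Gamma$ is a domain, so $m_1*\dots*m_r\neq0$, and some character of finite order has nonzero integral against it.
\end{proof}

\subsection{\bf Automorphic cohomology}

\subsubsection{\bf Nested tuples}
A tuple $X=(X_1,\dots,X_r)$ of pure cuspidal representations, of ranks $n_i$ with sum $N$, is \emph{nested} if $w(X_1)\geq\dots\geq w(X_r)$, the $N$ exponents at each $\iota$ are distinct, and the mirror reverses their order. We also write $X$ for the representation of $\GL_N(\A_F)$ obtained by normalized induction from the upper triangular parabolic subgroup. The summands of a pure representation form a nested tuple. Conjugates and subtuples of a nested tuple are nested. In Case II at most one $n_i$ is odd. Put $\sg(X)=\sum\sg(X_i)$, and let $b_N$ be the bottom degree $b_N^F$ of \cite{R}. We need three standard facts.

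(a) The representation $X^\natural_\infty$ is irreducible, generic and cohomological for the weight $\mu^\iota_i=x^\iota_i+i-1$, where $x_1^\iota>\dots>x_N^\iota$ are the exponents. Its cohomology starts in degree $b_N$, where each permissible signature occurs once \cite[\S1.1]{JLS}. For even $N$ every signature is permissible. For odd $N$ the permissible one is the central character of $X^\natural_\infty\otimes\M\du_\mu$ at $-1$. At $v\in S_r$ this equals $\sg_v(X)(-1)^{(N-1)/2+N(N-1)/2}=\sg_v(X)$.

(b) For finite $v$, the representation $X_v$ is a standard module. Indeed, by the bound of Jacquet--Shalika \cite{JS1}, passing to the Langlands order only exchanges essentially square-integrable representations whose real exponents differ by less than $1$, and these are not linked. So $X_v^\natural$ is isomorphic to its space of Whittaker functions \cite{JS2}. By uniqueness of the Whittaker functional its endomorphisms are scalars.

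(c) No two $X_i$ differ by a power of $|\ |$. Hence the Eisenstein series and the intertwining operators attached to $X$ are holomorphic at our point \cite{MW1}. The values $\<X_i,X_j\du\>$ for $i<j$ are finite and nonzero, so the Eisenstein series is generic \cite{Sh}. It therefore realizes $X^\natural$ in automorphic forms, each determined by its Whittaker function.

\subsubsection{\bf The periods}
For each isomorphism class of $X_\infty$ and each permissible $\epsilon$, fix a generator of the $\epsilon$-part of the bottom cohomology of $\Whit(X^\natural_\infty)\otimes\M\du_\mu$. By (c) it defines a map
$$
\F^\epsilon_X:\Whit(X^\natural_f)\longrightarrow H^{b_N}(S^{G_N},\widetilde\M\du_\mu)(\epsilon).
$$

\begin{lem}\label{lem:franke}
The map $\F^\epsilon_X$ is an isomorphism onto the generalized eigenspace for the unramified Hecke eigenvalues of $X^\natural$.
\end{lem}

\begin{proof}
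By \cite[Thm.\,18]{Fr}, \cite{FS} and \cite{JS1}, this eigenspace is computed by the space $\mathcal A_X$ of automorphic forms with the cuspidal support of $X^\natural$. No Levi subgroup has residual spectrum with this support \cite{MW1}. So Franke's filtration \cite[Thm.\,14]{Fr} has a single step. It identifies $\mathcal A_X$ with the representation induced from the cuspidal datum tensored with $\C[\mathfrak a]$, where $\mathfrak a$ is the Lie algebra of the split centre of the Levi subgroup modulo that of $G_N$. The constants in $\C[\mathfrak a]$ give $X^\natural$.

Apply \cite[Thm.\,III.3.3]{BW} to both induced representations. Since the mirror reverses the exponents, the Kostant representative that occurs has length $\frac d2\sum_{i<j}n_in_j=b_N-\sum b_{n_i}$. In degree $b_N$ only the bottom classes of the $X_i$ and $H^0(\mathfrak a,\cdot)$ contribute, and $H^0(\mathfrak a,\C)=H^0(\mathfrak a,\C[\mathfrak a])$.
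\end{proof}

Let $\sigma$ act on Whittaker functions by ${}^\sigma W(g)=\sigma(W(t_{\sigma,N}g))$, where $t_{\sigma,N}={\rm diag}(t_\sigma^{1-N},\dots,t_\sigma^{-1},1)$. By the lemma and (b), there is a nowhere vanishing family $p^\epsilon(X)$ with
$$
\sigma\big(\F_X^\epsilon(W)\big)=p^\epsilon(X)(\sigma)^{-1}\,\F^\epsilon_{{}^\sigma\!X}({}^\sigma W).
$$
For cuspidal $X$ its class in $\cP$ is that of the Betti--Whittaker period of $X^\natural$ defined in \cite{RS}. Twisting by $|\ |^k$ is cup product with a rational class of degree zero and signature $(-1)^k$. Thus the period of $X^\natural(k)$ for the signature $\epsilon$ is $\approx p^{(-1)^k\epsilon}(X)$.

The next two relations follow the pattern of \cite{Ma,GH,Ch} and of \cite{HR}, respectively.

\begin{prop}\label{prop:eis}
\begin{enumerate}
\item If a nested tuple is cut as $X=(X',X'')$, with ranks $n'$ and $n''$, then
$$
p^\epsilon(X)\ \approx\ p^{(-1)^{n''}\epsilon}(X')\,p^\epsilon(X'')\,\G(X'')^{n'}\,\<X',(X'')\du\>.
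$$
\item Let $(\pi,\rho)$ be a critical pair of pure representations of even ranks, with $w(\pi)+w(\rho)\geq1$. Then $(\pi,\rho(-1))$ is critical with the same types, and $\<\pi,\rho(-1)\>\approx\<\pi,\rho\>$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The representation $X^\natural$ is the unnormalized induction of $(X')^\natural(n'')\boxtimes(X'')^\natural$ from the parabolic subgroup $P$ of type $(n',n'')$. Let $f$ be a finite-adelic section with values in the Whittaker models, and let ${\rm Eis}(f)$ be the Eisenstein class of signature $\epsilon$ that it defines with a fixed archimedean class. Restrict to the boundary face of $P$, and project to the Hecke eigenvalues of $(X',X'')$ on the Levi subgroup. This operation commutes with $\autc$ and retains only the term $f$ of the constant term. By \cite[Thm.\,III.3.3]{BW}, the result is $f$ followed by the maps $\F$ of the two blocks, both with signature $\epsilon$, times a nonzero archimedean constant. The operation is injective on the eigenspace of Lem.\,\ref{lem:franke}. Hence
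$$
f\longmapsto {\rm Eis}(f)\big/\big(p^{(-1)^{n''}\epsilon}(X')\,p^\epsilon(X'')\big)
$$
commutes with $\autc$, up to a family depending only on $X'_\infty$ and $X''_\infty$.

By Shahidi's formula \cite{Sh}, the finite part of the Whittaker function of the Eisenstein series is $\<X',(X'')\du\>^{-1}J(f)$. Here $J=\otimes J_v$, and
$$
J_v(f)(g)=L_v(1,X'\times(X'')\du)\int f(wug)(1,1)\,\psi^{-1}(u)\,du
$$
is a stable integral, with $w$ exchanging the two blocks. Since $wt_{\sigma,N}w^{-1}={\rm diag}(t_{\sigma,n'},t_\sigma^{-n'}t_{\sigma,n''})$, a change of variables gives ${}^\sigma J(f)=\sigma(\omega_{X''}(t_\sigma))^{-n'}J({}^\sigma\!f)$. So $\G(X'')^{n'}J$ commutes with $\autc$, and (1) follows.

(2) Of the two numbers $x+y$ and $x^*+y^*$, one is at most $-1$, so the other is at least $2$. This proves the first claim and shows that $X=(\pi,\rho\du)$ is nested. Restrict ${\rm Eis}(f)$ also to the face of type $(m,n)$, and project to the eigenvalues of $(\rho\du,\pi)$. As $n$ and $m$ are even, the classes on both faces are normalized by the same product $p^\epsilon(\pi)p^\epsilon(\rho\du)$. The second restriction is obtained from the first by the standard intertwining operator. At infinity this is an isomorphism, because $X_\infty$ is an irreducible standard module. Its finite part therefore commutes with $\autc$ up to an archimedean family.

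That finite part is $\<\pi,\rho(-1)\>/\<\pi,\rho\>$ times $\otimes N_v$, where $N_v$ is the local integral multiplied by $L_v(1,\pi\times\rho)/L_v(0,\pi\times\rho)$. The operator $N_v$ is holomorphic and nonzero at our point \cite[Ch.\,I]{MW1}. It commutes with $\autc$, because the integral deformed by $|\det|^s$ is a Laurent series in $q_v^{-s}$ whose coefficients are finite sums. This proves (2).
\end{proof}

\subsection{\bf The main identity}\label{sec:identity}
Let $X$ and $Y$ be nested tuples of ranks $N$ and $N-1$, with black and white points as in \ref{sec:critical}. They are \emph{interlaced} if the colours alternate at every $\iota$. This is the condition $\mu\du\succ\lambda$ of \cite{R} for the weights of $X^\natural$ and $Y^\natural(2-N)$, and it implies that all pairs $(X_i,Y_j)$ are critical.

Consider the triples $(I,J,e)$, where $X_I$ and $Y_J$ are nonempty subtuples of equal rank and $e\in\{0,1\}$. We call $(X,Y)$ \emph{separated} if one can assign distinct finite places $v=v(I,J,e)$ to these triples so that $X_v$ and $Y_v$ are irreducible, and $X_I(e)_v$ and $(Y_J\du)_v$ have different cuspidal supports. Both conditions are stable under $\autc$.

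\begin{thm}[Main identity]\label{thm:identity}
If $(X,Y)$ is interlaced and separated, and $\epsilon=\sg(X)+\sg(Y)$, then
$$
\<X,Y\>\ \approx\ p^\epsilon(X)\,p^\epsilon(Y)\,\G(Y).
$$
\end{thm}

If $X$ is cuspidal there are no triples, and if $Y$ is also cuspidal this is the theorem of \cite{R}. The proof occupies the rest of this section.

\subsubsection{\bf A closed subset of the boundary}
Let $G=\GL_N$, let $H=\GL_{N-1}$ act on $\<e_1,\dots,e_{N-1}\>$, and embed $H$ diagonally in $\bG=G\times H$. Put $\Theta=X^\natural\boxtimes Y^\natural(2-N)$. Its Rankin--Selberg $L$-function has finite part $\<X,Y\>$ at $\frac12$. Let $\cE$ be its coefficient system; by interlacing, $\cE$ has a nonzero $H$-invariant linear form, unique up to a scalar.

Let $T$ be a nonempty finite set of finite places containing all $v(I,J,e)$. Fix a sufficiently small level $K^T\subset\bG(\A_{F,f}^T)$. Let $S\supset T$ be a finite set of finite places outside which $K^T$, $\Theta$ and $\psi$ are unramified. A subscript $\m$ denotes the generalized eigenspace for the Hecke eigenvalues of $\Theta$ outside $S$. For $K=K_TK^T$, let $\cS_K$ be the Borel--Serre compactification of $S^{G_N}\times S^{G_{N-1}}$ at level $K$. Let $\cY_K\to\cS_K$ be the diagonal map from the space $\tilde S^{G_{N-1}}$ of \cite{R}, which has dimension $D=b_N+b_{N-1}$. Write $\cS$ and $\cY$ for the inverse limits over $K_T$.

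Call a subspace $W$ of $F^N$ \emph{special} if it is $\<e_1,\dots,e_k\>$ with $1\leq k\leq N-1$, or $\<e_1,\dots,e_k,e_N\>$ with $0\leq k\leq N-2$. A nonempty chain of special subspaces has a parabolic stabilizer $R\subset G$, and $Q=R\cap H$ is parabolic in $H$. Put $\bR=R\times Q$, and write $\bP_W$ for $\bR$ if the chain is $\{W\}$. Each Levi block of $R$ that does not contain $e_N$ is also a block of $Q$. We call these the \emph{common blocks}; there is at least one. With $e(\bR)$ the Borel--Serre face, define closed subsets of $\cS$ by
$$
Z_\bR=\bR(F)\backslash\Big(\overline{e(\bR)}\times\bR(F_T)H(F_T)\times\bG(\A^T_{F,f})/K^T\Big),\qquad Z=\bigcup_WZ_{\bP_W}.
$$
They are stable under $H(F_T)$ and under the Hecke correspondences outside $S$. Closed faces meet only when the corresponding subspaces form a flag. Together with the condition at $T$, this shows that an intersection of sets $Z_{\bP_W}$ is empty unless the $W$ form a chain, and is then $Z_\bR$. The image $Z_K$ of $Z$ in $\cS_K$ is a finite union of closed faces.

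We record a consequence of reduction theory. Let $h$ lie in a Siegel set for $H$, with diagonal part $(h_1,\dots,h_{N-1})$. Insert $1$ in this list according to its size. Then $h$ lies in a Siegel set for the Borel subgroup of $G$ with $e_N$ inserted at that position. The largest ratio of consecutive terms of the new list is $\gg\|h\|^c$, for some $c>0$, and cutting there gives a special $W$. Thus:
\begin{equation}\label{eq:red}
\text{the simple roots of $\bG$ that define $\bP_W$ are $\gg\|h\|^c$ at $(h,h)$.}
\end{equation}
In particular, $\cY_K\to\cS_K\setminus Z_K$ is proper.

\subsubsection{\bf The regularized pairing}
Compute cohomology with coefficients in $\cE$ by Godement resolutions, and pass to the direct limit over $K_T$. This gives complexes of smooth $H(F_T)$-modules for $\cS$, $Z$ and the pair $(\cS,Z)$. Write $\bH^\bullet$ for the cohomology of their derived $H(F_T)$-coinvariants. There are spectral sequences $H_p(H(F_T),H^q)\Rightarrow\bH^{q-p}$, and a long exact sequence for the pair. The Hecke operators outside $S$ act locally finitely on all these groups, so taking $\m$-parts is exact.

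\begin{lem}\label{lem:coinv}
$\bH^\bullet(Z)_\m=0$.
\end{lem}

\begin{proof}
By Mayer--Vietoris it suffices to treat each $Z_\bR$. It fibres over $Q(F_T)\backslash H(F_T)$. Hence $H^q(Z_\bR)$ is the unnormalized induction $\Ind_{Q(F_T)}^{H(F_T)}V$, where $V$ is a representation of the Levi quotient of $\bR(F_T)$ coming from the cohomology of its locally symmetric spaces. By Shapiro's lemma we must show that $V_\m\otimes\delta_Q^{-1}$ has no homology for the Levi quotient of $Q(F_T)$.

The module $V_\m$ is a union of modules of finite length, so we may consider a single irreducible constituent. By \cite{Fr} and \cite{JS1}, it is $\delta_\bR^{1/2}$ times a representation whose cuspidal support is obtained by distributing the summands of $X^\natural$ and $Y^\natural(2-N)$ among the blocks. Choose a common block $\GL_k$, and let $I,J$ index the summands assigned to it. On this block $\delta_\bR^{1/2}\delta_Q^{-1}=|\det|^{e-1/2}$, where $e=1$ if it precedes the block of $e_N$ and $e=0$ otherwise. The twists defining $\Theta$ contribute $|\det|^{1/2}$. So $\GL_k(F_v)$ acts by a multiple of $\tau\otimes\tau'$, where $\tau$ and $\tau'$ are irreducible with the cuspidal supports of $X_I(e)_v$ and $Y_{J,v}$. The dual of $H_\bullet(\GL_k(F_v),\tau\otimes\tau')$ is ${\rm Ext}^\bullet(\tau,(\tau')\du)$, which vanishes for $v=v(I,J,e)$. The Hochschild--Serre spectral sequence finishes the proof.
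\end{proof}

Since $\cY$ has no cohomology above degree $D$, we can now define
$$
\Lambda:\ H^D(\cS)_\m\longrightarrow\bH^D(\cS)_\m\xleftarrow{\ \cong\ }\bH^D(\cS,Z)_\m\longrightarrow H^D_c(\cY)_{H(F_T)}\longrightarrow\C .
$$
The last map applies the invariant form on $\cE$ and integrates, weighting each level by its volume. The linear form $\Lambda$ is $H(F_T)$-invariant. Its construction is topological, so it commutes with $\autc$, up to scalars that depend only on $\cE$.

\subsubsection{\bf Comparison with a convergent integral}
Call an automorphic form $\phi\in\Theta$ \emph{good} if, for every special $W$, its constant term along $\bP_W$ vanishes on $\bP_W(F_T)H(F_T)\times\bG(\A_F^T)$.

\begin{lem}\label{lem:good}
A good form is rapidly decreasing on $H(F)\backslash H(\A_F)$. If $\omega$ is a closed $\cE$-valued $D$-form of level $K$ whose coefficients are good, then $\Lambda([\omega])=\int_\cY\omega$.
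\end{lem}

\begin{proof}
Near a point $z\in Z_K$, take corner coordinates $r_1,\dots,r_k\geq0$ vanishing at $z$; they are the inverses of simple roots. There $Z_K$ is a union of sets $\{r_\alpha=r_\beta=0\}$, with $\alpha=\beta$ when $Q=H$. Call a smooth form on the interior \emph{flat} if, near each such $z$ and for each of these sets, every derivative of its coefficients is
$$
O\big(\max(r_\alpha,r_\beta)^A(r_1\cdots r_k)^{-B}\big)\quad\text{for all $A$, with $B$ independent of $A$.}
$$
No condition is imposed at other boundary points. The approximation of an automorphic form by its constant term \cite[I.2.10]{MW2}, applied to the two factors of $\bG$ in turn, shows that good forms satisfy this bound. So $\omega$ is flat. By \eqref{eq:red}, good forms and flat forms decrease rapidly along $H$.

Flat forms make up a complex of fine sheaves on $\cS_K$, which resolves $\cE$ away from $Z_K$. At $z\in Z_K$ it is acyclic. Indeed, let $m_u$ multiply all the $r_i$ by $u$, and let $\mathsf e=\sum r_i\partial/\partial r_i$. Then $\eta\mapsto\int_0^1m_u^*(i_{\mathsf e}\eta)\,du/u$ converges, preserves the bounds, and is a contracting homotopy. Hence flat forms compute $H^\bullet(\cS_K,Z_K)$, and so does the subcomplex of forms vanishing near $Z_K$.

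Thus $\omega$ defines a relative class lifting $[\omega]$. This class lies in the $\m$-part because $\omega$ is a Hecke eigenform. Write $\omega=\omega_0+d\eta$, with $\omega_0$ vanishing near $Z_K$ and $\eta$ flat. Then $\Lambda([\omega])=\int_\cY\omega_0$, and $\int_\cY d\eta=0$ by Stokes' theorem and rapid decay.
\end{proof}

\begin{lem}\label{lem:unfold}
If $\phi$ is good, then $I(s,\phi)=\int_{H(F)\backslash H(\A_F)}\phi(h,h)|\det h|^s\,dh$ is entire. For ${\rm Re}(s)\gg0$ it equals the Rankin--Selberg integral $\Psi(s+\frac12)$ of the Whittaker function of $\phi$.
\end{lem}

\begin{proof}
The first claim follows from Lem.\,\ref{lem:good}. Choose a finite place $u\notin S$ at which $\phi$ is spherical. For $1\leq k<N$, let $J_k$ be the Jacquet module of $X_u^\natural$ of type $(k,N-k)$. A vector $\xi\in X^\natural_u$ gives the function $h\mapsto h\xi\in J_k$, which lies in a representation of $H(F_u)$ induced from type $(k,N-1-k)$. A uniformizer in the centre of $\GL_k$ satisfies a nonzero polynomial on $J_k$. Hence the spherical vectors in all these induced representations are killed by an element $z$ of the spherical Hecke algebra of $H(F_u)$ whose Satake transform has the form
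$$
\prod_{k=1}^{N-1}\ \prod_{i_1<\dots<i_k}q_k(z_{i_1}\cdots z_{i_k}),
$$
with nonzero polynomials $q_k$.

Apply $z$ to $\phi$ in the first variable. The form $z\phi$ is still good. Its constant terms of type $(k,N-k)$ in the first variable vanish on the mirabolic subgroup. So it has there the same Fourier--Whittaker expansion as a cusp form. The usual unfolding, absolutely convergent for ${\rm Re}(s)\gg0$, proves the lemma for $z\phi$. By invariance under $H(F_u)$, passing from $\phi$ to $z\phi$ multiplies both sides by the eigenvalue of $z$ on the dual of $Y^\natural(2-N+s)_u$. This eigenvalue is not identically zero in $s$.
\end{proof}

\subsubsection{\bf The proof of Theorem~\ref{thm:identity}}
For finite $v$, let $\ell_v$ be the local Rankin--Selberg integral on $\Theta_v$, divided by the local $L$-factor and evaluated at $\frac12$. Since $\Theta_v$ is a standard module, $\ell_v$ is a nonzero $H(F_v)$-invariant linear form \cite[\S\S2.7, 8.4, 9.4]{JPSS}. We first find good forms on which no $\ell_v$ vanishes.

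The constant term of $\Theta$ along $\bP_W$ is a sum of terms indexed by the subtuples $(I,J)$ assigned to the common block. As $W$ varies, these terms correspond to the triples $(I,J,e)$, with $e$ as in Lem.\,\ref{lem:coinv}. Each term factors through an intertwining operator $\Theta\to\Ind_{\bP_W}^\bG\Theta'$, where $\Theta'$ is induced from the redistributed summands. At $v=v(I,J,e)$ both sides are irreducible, so this operator is the tensor product of an isomorphism $M_v$ with a map away from $v$. Let $V_v\subset\Theta_v$ consist of the $\xi$ for which $M_v\xi$ vanishes on the closed set $\bP_W(F_v)H(F_v)$. Then
$$
\Theta_v/V_v\ \cong\ \Ind_{Q(F_v)}^{H(F_v)}\big(\Theta'_v\otimes\delta_{\bP_W}^{1/2}\big)\qquad\text{(unnormalized)}.
$$
By the computation in Lem.\,\ref{lem:coinv}, this has no invariant linear form. So $\ell_v$ is nonzero on $V_v$. Every vector whose components at the places $v(I,J,e)$ lie in the $V_v$ is good.

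Let $\xi=\otimes\xi_v$ be such a finite Whittaker vector, fixed by $K^T$. Let $\F(\xi)\in H^D(\cS)_\m$ be its class, with signatures $\epsilon$ and $(-1)^N\epsilon$ on the two factors. Lemmas \ref{lem:good} and \ref{lem:unfold} give
\begin{equation}\label{eq:pairing}
\Lambda(\F(\xi))=c_\infty\,\<X,Y\>\prod_{v\in S}\ell_v(\xi_v).
\end{equation}
Here $c_\infty$ is a constant of measures times the archimedean pairing of the two chosen generators, defined as in \cite{R}. It depends only on $X_\infty$ and $Y_\infty$, and it is finite because the point is critical. It is nonzero by the theorem of Jin--Liu--Sun \cite[Thm.\,1.6(b)]{JLS}: for irreducible generic cohomological representations with interlacing weights, this pairing is nonzero on permissible signatures whose product is $(-1)^N$.

At the places $v(I,J,e)$ the representation $\Theta_v$ is irreducible, so its invariant linear forms are multiples of $\ell_v$ \cite{AGRS}. Hence \eqref{eq:pairing} holds with no condition on the $\xi_v$ there. It holds likewise for all conjugates of $(X,Y)$. The substitution $h\mapsto t_\sigma^{-1}t_{\sigma,N-1}h$ in the local integrals gives
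$$
\textstyle\prod_v\ell_v({}^\sigma\xi_v)=\sigma(\omega_Y(t_\sigma))\,\sigma\big(\prod_v\ell_v(\xi_v)\big).
$$
Choose $\xi$ with all $\ell_v(\xi_v)\neq0$, shrinking $K^T$ at $S\setminus T$ if necessary. Applying $\sigma$ to \eqref{eq:pairing}, and using the equivariance of $\Lambda$ and the definition of the periods, proves the theorem. \qed

\section{\bf The proof of Theorem~\ref{thm:main}}

\subsection{\bf Completing a pair to an interlaced pair}
Let $(\pi,\rho)$ be a critical pair of pure representations. We allow one of them to be empty, with all its $L$-values and periods equal to $1$. A \emph{completion} consists of finite lists $A=(A_i)$ and $B=(B_j)$ of pure cuspidal elementary representations such that:
\begin{itemize}
\item ordered by $w$, the summands of $\pi$ and the $A_i$ form a nested tuple $X$, the summands of $\rho$ and the $B_j$ form a nested tuple $Y$, and $(X,Y)$ is interlaced;
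\item none of the pairs $(\pi,B_j)$ and $(A_i,\rho)$ is central.
\end{itemize}

In Case II the mirror permutes the points at each $\iota$, and has one fixed point if $n+m$ is odd. If both ranks are even in Case II, we must first be given a \emph{pivot}. This is a Hecke character, declared black or white, whose point lies between the two middle points of $\pi$ and between those of $\rho$ at every $\iota$, and is not the centre of the representation of the other colour. It becomes a member of $A$ or $B$. In all cases, a \emph{slot} is an interval between two consecutive points of the same colour.

\begin{lem}\label{lem:complete}
Suppose that, of every slot and its mirror image, at least one has length $\geq2$. Then there is a completion, depending only on $\pi_\infty$, $\rho_\infty$ and the pivot. It can be taken to be the same for $(\pi,\chi)$ and $(\pi,\chi')$ if $\chi,\chi'$ are characters with $\ba_\pi(\chi)=\ba_\pi(\chi')$.
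\end{lem}

\begin{proof}
No slot is its own mirror image. For each pair of mirror slots, choose a point $u$ in one and a point $u'$ in the other, of the missing colour; black points are integers and white points lie in $\frac12+\Z$. There are at least two possible values of $u+u'$. So we can arrange that $(u+u')/2$ is not the centre of the representation of the other colour. Introduce a character (Case I) or an induced representation of rank two (Case II) with the points $u,u'$ at this place of $F_1$. At each other place give it points $U$ and $u+u'-U$, with $|U|$ large and still to be chosen. Add further representations that are far away at every place, and whose centres avoid those given, until there is one more black point than there are white points. We may assume that at least two of these are black.

At each place the near points now alternate, and the mirror reverses them. Choose the numbers $U$ large and far apart, so that the mirror reverses all the points. Subject to this they can be put in any order, and in Case I on either side. In Case I, attach a far black point to each white end of the near string. In Case II the two ends have the same colour, and we attach a far black pair if they are white. By the total count, the remaining far points are equally divided between the colours, and we attach them alternately. This gives a completion. The pairs $(\pi,\chi)$ and $(\pi,\chi')$ have the same slots and the same sequence of colours, which gives the last assertion.
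\end{proof}

Place $A_i$ after $\pi$ in $X$ if $w(A_i)\leq w(\pi)$, and put $A_i^*=A_i\du$. Otherwise place it before $\pi$, and put $A_i^*=A_i\du(-1)$. In both cases $(\pi,A_i^*)$ is critical and not central, and its type counts the exponents of $A_i$ below each exponent of $\pi$. Let $\epsilon=\sg(X)+\sg(Y)$, and let $\epsilon_\pi=(-1)^k\epsilon$, where $k$ is the total rank of the $A_i$ after $\pi$. Define $B_j^*$ and $\epsilon_\rho$ in the same way from $\rho$ and $Y$. Set
$$
U(\pi)=p^{\epsilon_\pi}(\pi)\frac{\prod_i\<\pi,A_i^*\>}{\prod_j\<\pi,B_j\>},\qquad
V(\rho)=p^{\epsilon_\rho}(\rho)\,\G(\rho)\frac{\prod_j\<\rho,B_j^*\>}{\prod_i\<\rho,A_i\>}.
$$
These families vanish nowhere. Let $\tilde\bs^\epsilon_m$ be defined like $\bs^\epsilon_m$, with the weight $(m,\dots,2,1)$.

\begin{prop}\label{prop:compare}
Suppose that finitely many pairs $(\pi,\rho)$ have a common completion. After twisting the $A_i$ and $B_j$ suitably, each of these pairs satisfies
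$$
\<\pi,\rho\>\ \sim\ c\,U(\pi)\,V(\rho),
$$
where $c\in\cP$ depends only on $\pi_\infty$, $\rho_\infty$, $A$ and $B$. Moreover,
\begin{equation}\label{eq:stair}
\begin{aligned}
\textstyle\ba_\pi(\rho)+\sum_j\ba_\pi(B_j)-\sum_i\ba_\pi(A_i^*)&=\bs_n^{\epsilon_\pi},\\
\textstyle\ba_\rho(\pi)+\sum_i\ba_\rho(A_i)-\sum_j\ba_\rho(B_j^*)&=\tilde\bs_m^{\epsilon_\rho}.
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
By criticality, no summand of $\pi(e)$ is dual to a summand of $\rho$. So by \cite{JS1}, each triple $(I,J,e)$ that involves only summands of $\pi$ and $\rho$ has different cuspidal supports at infinitely many places. Choose a finite set $T$ containing distinct such places for all these triples, and one more place for each remaining triple. By the Grunwald--Wang theorem we can twist the $A_i$ and $B_j$ to be so ramified at $T$ that each has inertial support disjoint from those of all other summands of $X$ and $Y$ and of their duals. Local components of pure representations are irreducible. Hence $X_v$ and $Y_v$ are irreducible for $v\in T$, and $(X,Y)$ is separated.

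One of the lists $A,B$ comes entirely from characters of $\tF$. Twist its members by Lem.\,\ref{lem:nonvan} so that all $\<A_i,B_j\>$ are nonzero. These twists are unramified at $T$, so $(X,Y)$ stays separated. By \eqref{eq:kufner} the conjugates of the $\<A_i,B_j\>$ are also nonzero.

Apply Thm.\,\ref{thm:identity}. Expand $p^\epsilon(X)$ by Prop.\,\ref{prop:eis}(1), cutting before and after $\pi$. Apart from factors that depend only on $A$ and $\pi_\infty$, we get $p^{\epsilon_\pi}(\pi)$, a factor $\<\pi,A_i\du\>$ for each $A_i$ after $\pi$, and a factor $\<A_i,\pi\du\>\G(\pi)^{{\rm rank}\,A_i}$ for each $A_i$ before $\pi$. By \eqref{eq:fe} the last factor is $\approx\G(A_i)^n\<\pi,A_i^*\>$. Treating $Y$ in the same way gives the formula.

If $x_i$ is the $r$-th largest exponent of $X$, it lies above $N-r$ white points and $N-r$ black points, and $n-i$ of the latter belong to $\pi$. So the $i$-th entry on the left of the first identity is $n-i$. The $r$-th largest exponent $y$ of $Y$ has $x+y\geq0$ for $N-r$ exponents $x$ of $X$, and exceeds $N-1-r$ exponents of $Y$. This gives the entries $m-i+1$ in the second identity.

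It remains to check the signs when $S_r\neq\emptyset$. Exactly one summand of $X$ or $Y$ has odd rank. If $n$ is odd, both sides of the first identity have $t=0$. If $n$ is even, the left side has $t=\sg(Y)-\sum\sg(A_i^*)$. This equals $-\epsilon$ if the odd summand is an $A_i$ after $\pi$, and $\epsilon$ otherwise, so it equals $\epsilon_\pi$. The same argument applies to $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Replace $\rho$ by $\rho(j-1)$. No pivot is needed, and \eqref{eq:weak} says that every slot has length at least $2$. Apply Lem.\,\ref{lem:complete}, and then Prop.\,\ref{prop:compare} to the four pairs.
\end{proof}

\subsection{\bf Two representations with the same component at infinity}
Let $\pi,\pi'$ be pure of regular weight, with $\pi_\infty\cong\pi'_\infty$. A \emph{test representation} is an elementary $B$ such that $(\pi,B)$ is critical and not central. If $B$ is induced from $\chi$, its exponents need not be distinct, and we read $\<\pi,B\>$ as $\<\pi_{\tF},\chi\>$. Put
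$$
\Delta(B)=\<\pi,B\>/\<\pi',B\>\ \in\ \cP,
$$
and extend this multiplicatively to sums of test representations.

\begin{prop}\label{prop:delta}
The types of test representations generate $\T_n$, and there is a homomorphism $\Delta=\Delta_{\pi,\pi'}:\T_n\to\cP$ with $\Delta(B)=\Delta(\ba_\pi(B))$ for every test representation $B$.
\end{prop}

The exchange of infinity types in the proof is in the spirit of \cite{HL}, and the use of base change to separate signs is suggested by \cite{Yo1}.

\begin{proof}
Let $B,B'$ be pure sums of test representations with $\sg(B)=\sg(B')$, and suppose that $(\pi,B)$ and $(\pi,B')$ have a common completion. Then Prop.\,\ref{prop:compare} gives
\begin{equation}\label{eq:exchange}
\Delta(B)=U(\pi)/U(\pi')=\Delta(B').
\end{equation}
By Lem.\,\ref{lem:complete}, it follows that the value of $\Delta$ on a character depends only on its type. This holds over every base field.

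\emph{Case I.} The type of a character is given by a function $g:\Phi\to\{0,\dots,n\}$, where $g(\iota)$ is the number of black points above its point $u_\iota$. Every $g$ occurs. Indeed, by regularity we can choose $u_\iota$ so that $u_\iota$ and $u_\iota-1$ both lie in the required interval, and then take $u_{\bar\iota}=w(\pi)+1-u_\iota$. Write $\Delta(g)$ for the value.

Let $\chi$ have type $g$. Let $\chi'$ have $w(\chi')=w(\chi)$ and points far above all others at each $\iota\in\Phi$, so that it has type $0$. Exchanging the exponents of $\chi$ and $\chi'$ at one place of $F_1$ gives two new characters whose sum has the same archimedean component as $\chi\boxplus\chi'$. All slots have length at least $2$, so \eqref{eq:exchange} applies. Doing this at one place after another yields
\begin{equation}\label{eq:local}
\Delta(g)=\Delta(0)\prod_{\iota\in\Phi}\Delta_\iota(g(\iota)),\qquad\Delta_\iota(k)=\Delta(g_{\iota,k})/\Delta(0),
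\end{equation}
where $g_{\iota,k}$ is $k$ at $\iota$ and $0$ elsewhere. The type of $0$, together with the differences of the types of $g_{\iota,k}$ and $0$ for $k\geq1$, is a basis of $\T_n$. So \eqref{eq:local} proves the proposition.

\emph{Case II.} Apply Case I to the base changes of $\pi$ and $\pi'$ to $\tF$. This gives \eqref{eq:local} for induced test representations. Such a representation has two points at $\iota$, with $g(\iota)$ and $n-g(\iota)$ black points above them. For $k\neq n/2$, take a character of type $g_{\iota,k}$ and exchange its two exponents above $\iota$. The two induced representations are pure and have the same archimedean component. If $n$ is even, they have no point between the middle points of $\pi$, and regularity allows a white pivot at $w(\pi)/2+\frac12$ or $w(\pi)/2+1$. So \eqref{eq:exchange} gives $\Delta_\iota(k)=\Delta_\iota(n-k)$.

The differences of the types of $g_{\iota,k}$ and $0$, for $1\leq k\leq n/2$, form a basis of the subgroup of $\T_n$ with purity weight $0$ and $t=0$. For odd $n$, the type of $0$ completes this to a basis of $\T_n$, and we are done.

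For even $n$ there are also test characters $\chi$ of $F$. Their points lie between the middle points of $\pi$, and $t=\sg(\chi)\in\{\pm1\}^{S_r}$ is arbitrary. Write $\Delta[t]$ for $\Delta(\chi)$. Base change to $\tF$ gives
\begin{equation}\label{eq:pm}
\Delta[t]\,\Delta[-t]=\Delta(g)\quad\text{for the constant function }g=n/2.
\end{equation}
For real places $v\neq v'$, choose a quadratic extension $F'/F$ in which exactly these two real places become complex. Let a superscript denote a change of sign at the places indicated. The value of $\Delta$ over $F'$ on the base change of $\chi$ is $\Delta[t]\Delta[t^{vv'}]$. The type of this base change does not involve $t_v$ or $t_{v'}$. Hence $\Delta[t]\Delta[t^{vv'}]=\Delta[t^v]\Delta[t^{v'}]$, and so
$$
\Delta[t]=\Delta[+]\prod_{v:\,t_v=-1}\Delta_v
$$
for some $\Delta_v\in\cP$. The type with signs $+$, and the differences of the types with signs $+^v$ and $+$, complete the basis above to a basis of $\T_n$. The homomorphism defined by $\Delta$ on this basis has the right value on all characters. By \eqref{eq:pm} it has the right value on $g=n/2$, and then on every $g$ by \eqref{eq:local}.
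\end{proof}

Since $\<\pi(k),B\>=\<\pi,B(k)\>$, we have
\begin{equation}\label{eq:tate}
\Delta_{\pi(k),\pi'(k)}(a,t)=\Delta_{\pi,\pi'}(a,(-1)^kt).
\end{equation}
Next apply Prop.\,\ref{prop:compare} with one member of the pair empty. If a pivot is needed, put it at distance $\frac12$ or $1$ from the centre, with any signs. We get $U(\pi)\sim U(\pi')$, and likewise $V(\rho)\sim V(\rho')$ for pure $\rho,\rho'$ of regular weight with $\rho_\infty\cong\rho'_\infty$. By \eqref{eq:stair} this says that, for all permissible $\epsilon$,
\begin{equation}\label{eq:bw}
\frac{p^\epsilon(\pi)}{p^\epsilon(\pi')}=\Delta_{\pi,\pi'}(\bs_n^\epsilon),\qquad
\frac{p^\epsilon(\rho)\G(\rho)}{p^\epsilon(\rho')\G(\rho')}=\Delta_{\rho,\rho'}(\tilde\bs_m^\epsilon)\qquad\text{in }\cP.
\end{equation}

\begin{thm}\label{thm:relative}
Let $\pi,\rho$ be pure and satisfy the hypotheses of Thm.\,\ref{thm:main}(2), and let $j$ be critical with types $\ba,\bb$. Let $\pi',\rho'$ be pure with the same archimedean components, and suppose that $L_f(j,\pi'\times\rho')\neq0$. Then
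$$
L_f(j,\pi\times\rho)\ \sim\ \Delta_{\pi,\pi'}(\ba)\,\Delta_{\rho,\rho'}(\bb)\,L_f(j,\pi'\times\rho').
$$
\end{thm}

\begin{proof}
By \eqref{eq:tate} we may take $j=1$. Suppose that $(\pi,\rho)$ has a completion. By \eqref{eq:stair} and \eqref{eq:bw}, $U(\pi)/U(\pi')=\Delta_{\pi,\pi'}(\ba)$ and $V(\rho)/V(\rho')=\Delta_{\rho,\rho'}(\bb)$. The theorem then follows from Prop.\,\ref{prop:compare}. By Lem.\,\ref{lem:complete}, this settles everything except two even ranks in Case II.

In that case $t=t'=0$. Put $\delta=w(\pi)+w(\rho)$, and suppose first that $|\delta|\leq1$. The centres satisfy $c_\pi-c_\rho=(\delta+1)/2\in[0,1]$. Let $c$ be the integer with $c-c_\rho\in\{\frac12,1\}$. The middle points of $\rho$ are at distance at least $1$ from $c_\rho$, and at least $\frac32$ if $c_\rho\in\Z$. So $c$ lies between them. The middle points of $\pi$ are at least $3$ apart by hypothesis, and $|c-c_\pi|\leq1$, so $c$ lies between them too. Thus $c$ gives a black pivot. If it bounds two slots, their lengths add up to at least $3$. Lem.\,\ref{lem:complete} now gives a completion.

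If $\delta\geq2$, replace $\rho,\rho'$ by $\rho(-1),\rho'(-1)$. All values involved are non-central. By Prop.\,\ref{prop:eis}(2) and \eqref{eq:tate} the assertion is unchanged, so we reduce to $\delta\in\{0,1\}$.

Finally let $\delta\leq-2$. Applying \eqref{eq:fe} to test representations gives
$$
\Delta_{\pi,\pi'}(\ba)=\big(\G(\pi)/\G(\pi')\big)^m\,\Delta_{\pi\du,(\pi')\du}(\ba\du),\qquad\ba\du=((m-a^\iota_{n+1-i}),-t),
$$
for any type $\ba$ of purity weight $m$, since both sides are multiplicative in $\ba$. The same holds for $\rho$. By \eqref{eq:fe} for $(\pi,\rho)$ and $(\pi',\rho')$, the assertion is therefore equivalent to the one for $(\pi\du,\rho\du(-1))$, where $\delta$ is replaced by $-\delta-2\geq0$.
\end{proof}

\subsection{\bf The periods of a model}\label{sec:models}
We carry out Yoshida's argument \cite{Yo2} over $F$, keeping track of $\autc$. Let $\pi^0$ be a model of regular weight. Let $M$ be its motive over $F$, a sum of motives of Hecke characters and of their restrictions of scalars from $\tF$. Take coefficients in a Galois number field $E\subset\C$ containing the conjugates of $\tF$.

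The de Rham realization is a sum $\bigoplus_\iota D_\iota$ of $E$-spaces, and the filtration on $D_\iota$ jumps at the $-x_i^\iota$. Choose bases adapted to these filtrations. Choose $E$-bases of the Betti realizations $M_\iota$ that are exchanged by complex conjugation at complex places and consist of eigenvectors at real places. Let $g_\iota(\sigma)$ be the matrix of the comparison isomorphism $M_\iota\otimes_\sigma\C\to D_{\sigma^{-1}\iota}\otimes_\sigma\C$, and put $g_v=(g_\iota)_{\iota|v}$. Changes of basis act on $g_v\in\prod_{\iota|v}\GL_n$ through a Borel subgroup for each $\iota$ on one side, and through a group $H_v$ on the other. Here $H_v$ is the diagonal $\GL_n$ if $v$ is complex, and $\GL_{n^+}\times\GL_{n^-}$ if $v$ is real. This action has a dense orbit. Fix a rational point in it once and for all, equal to $1$ when $n=1$.

Let $M'$ be the motive of a second model $\rho^0$, and let $j$ be critical with types $\ba,\bb$. By definition \cite{De}, the $\sigma$-component of $c^+({\rm Res}_{F/\Q}(M\otimes M')(j))$ is
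$$
\pm(2\pi i)^{jdnm/2}\prod_{v|\infty}f_v\big(g_v(\sigma),g'_v(\sigma)\big).
$$
Here $f_v$ is the determinant of the map from the $(-1)^j$-eigenspace of complex conjugation on $\bigoplus_{\iota|v}M_\iota\otimes M'_\iota$ to the de Rham quotient indexed by the pairs of exponents with $x+y+j\geq1$. The sign, which comes from ordering the bases, and the integer coefficients of the polynomial $f_v$ depend only on $\sigma$, $\ba$, $\bb$ and $(-1)^j$.

As a function of $g_v$, the polynomial $f_v$ is an eigenfunction for the action above. Its character is ${}^\sigma\!a^\iota$ on the Borel subgroup at $\iota$. On $H_v$ it is $\det^m$ if $v$ is complex, and $\det_+^{(m-t_v)/2}\det_-^{(m+t_v)/2}$ if $v$ is real. This character depends only on ${}^\sigma\!\ba$, and does so additively. Because of the dense orbit, there is at most one rational eigenfunction $f_{{}^\sigma\!\ba,v}$ with this character and value $1$ at the base point. So $f_v$ is a rational multiple of $f_{{}^\sigma\!\ba,v}\otimes f_{{}^\sigma\bb,v}$. Define
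$$
P^0(\pi^0,\ba)(\sigma)=\prod_{v|\infty}f_{{}^\sigma\!\ba,v}(g_v(\sigma)).
$$

The factorization in the first variable also applies when $M'$ is the motive of any test representation. Deligne's period is invertible, so $P^0(\pi^0,\ba)$ is defined and nowhere zero for the types of test representations. By uniqueness it extends multiplicatively to $\T_n$. A change of bases multiplies it by $\sigma(e)$ with $e\in E^\times$. We obtain a homomorphism $P^0(\pi^0,\cdot):\T_n\to\cP$.

The motive ${\rm Res}_{F/\Q}(M\otimes M')$ is a sum of restrictions of motives of Hecke characters of $\tF$. So \eqref{eq:kufner} gives
\begin{equation}\label{eq:cm}
L_f(j,\pi^0\times\rho^0)\ \sim\ \kappa\,(2\pi i)^{jdnm/2}\,P^0(\pi^0,\ba)\,P^0(\rho^0,\bb),
\end{equation}
where the family $\kappa$ has values in $\Q^\times$ and depends only on $\ba$, $\bb$ and $(-1)^j$. Applying \eqref{eq:kufner} in the same way with test representations, we find for two models $\pi^0,\pi^1$ of the same representation that
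\begin{equation}\label{eq:twomodels}
\Delta_{\pi^0,\pi^1}(\ba)=P^0(\pi^0,\ba)/P^0(\pi^1,\ba).
\end{equation}

\subsection{\bf Conclusion of the proofs}
For pure $\pi$ of regular weight, with model $\pi^0$, define
$$
P(\pi,\ba)=\Delta_{\pi,\pi^0}(\ba)\,P^0(\pi^0,\ba)\ \in\ \cP.
$$
By \eqref{eq:twomodels} this is independent of the model, and $P(\pi,\ba)/P(\pi',\ba)=\Delta_{\pi,\pi'}(\ba)$. It is multiplicative in $\ba$, which is (1) of Thm.\,\ref{thm:main}. For (2), one of the models $\pi^0,\rho^0$ comes entirely from characters of $\tF$. Twist these by Lem.\,\ref{lem:nonvan} so that $L_f(j,\pi^0\times\rho^0)\neq0$, and combine Thm.\,\ref{thm:relative} with \eqref{eq:cm}. For (3), the first formula of \eqref{eq:bw} shows that the class $p_\infty=p^\epsilon(\pi)/P(\pi,\bs_n^\epsilon)$ depends only on $\pi_\infty$ and $\epsilon$.

So far $P$, $\kappa$ and $p_\infty$ are classes of families. We must represent them by functions of the data $\mathcal D=(\pi,\ba)$, $(\ba,\bb,(-1)^j)$ and $(\Pi_\infty,\epsilon)$, respectively. In each case the construction shows that, if $u$ represents the class for $\mathcal D$, then $\sigma\mapsto u(\sigma\gamma)$ represents the class for ${}^\gamma\mathcal D$. We can take $u$ to factor through ${\rm Gal}(E/\Q)$, for a Galois number field $E$ over which $\mathcal D$ is defined. For $\gamma$ in the stabilizer of $\mathcal D$, write $u(\sigma\gamma)=\sigma(e_\gamma)u(\sigma)$. Then $e_\gamma\in E^\times$ is a cocycle, so $e_\gamma=\gamma(e)/e$ for some $e\in E^\times$, by Hilbert's Theorem 90. The equivalent family $u(\sigma)/\sigma(e)$ depends only on ${}^\sigma\mathcal D$, and defines the required function on the orbit of $\mathcal D$. For $\kappa$ its values are algebraic. This proves Thm.\,\ref{thm:main}. \qed

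\begin{proof}[Proof of Corollary~\ref{cor:gross}]
This follows from Thm.\,\ref{thm:main}(2) once we check the extra hypothesis for two even ranks in Case II. The centre is an integer, so one of $w(\pi),w(\rho)$ is odd. By symmetry let it be $w(\pi)$. The middle exponents of $\pi$ then differ by an odd number, which is at least $3$ by regularity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twist}]
The representation $\rho^0\otimes\chi$ is a model of $\rho\otimes\chi$. We have $\Delta_{\rho\otimes\chi,\rho^0\otimes\chi}=\Delta_{\rho,\rho^0}$, since twisting a test representation by $\chi$ does not change its type. Twisting by $\chi$ multiplies the period matrix at $\iota$ by the period of $\chi$ at $\iota$, and $f_{\bb,v}$ is homogeneous of degree $\sum_kb_k^\iota$ in that matrix. Hence $P(\rho\otimes\chi,\bb)\sim P(\rho,\bb)P(\chi,|\bb|)$, which gives the formula.

If $\sum_kb^\iota_k$ is constant, it equals $nm/2$, so $|\bb|=\frac{nm}2\tilde\bs^\epsilon_1$. The cohomology class of $\chi$ is the function $\chi$ itself, so $p^\epsilon(\chi)\sim p^\epsilon(1)$. The second formula of \eqref{eq:bw}, applied to $\chi$ and the trivial character, now gives $P(\chi,\tilde\bs_1^\epsilon)\sim\G(\chi)$.
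\end{proof}

\end{document}
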